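\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\uH}{\overline{H}}
\newcommand{\lH}{\underline{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1.} #2\par\smallskip}

\begin{document}

\title[Nonuniqueness and resolutivity]{Nonuniqueness and resolutivity for the porous medium equation in noncylindrical domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for
\[
u_t-\Delta u^m=0
\]
in a bounded open subset of space-time. For every $m>0$, $m\neq1$, and in every dimension, we construct a domain $\{0<t<T,\ |x|<R(t)\}$ with $R\in C^{1/2}$, and a positive continuous boundary function that is attained continuously by a continuum of classical solutions. Hence the comparison principle and Wiener's resolutivity theorem do not extend from cylinders to general domains. The exponent $1/2$ is optimal, and the construction applies to every nonlinear filtration equation. In the opposite direction, for $m>1$ and in an arbitrary bounded open set, we show that smooth positive data, as well as generic continuous positive data, are resolutive.
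\end{abstract}

\maketitle

{\bf Key words}: {\sl porous medium equation, comparison principle, Perron's method, $L^1$-contraction, truncated potentials.}

\section{Introduction and main results}

Let $D$ be a bounded open subset of $\RR\times\RR^N$, $N\ge1$. This paper deals with the Dirichlet problem, with continuous boundary values, for the equation
\begin{equation}\label{eq}
\cL u:=u_t-\Delta\phi(u)=0\quad\text{in }D.
\end{equation}
Here $\phi$ is a smooth function with $\phi'>0$ on an open interval $I$. The model case is the porous medium equation, in which $\phi(u)=u^m$, $m>1$ and $I=(0,\infty)$.

In a general set the problem is posed by Perron's method, which we recall in the model case (see \cite{KLL,BBGS}). A lower semicontinuous function $v\ge0$, finite on a dense set, is \emph{superparabolic} if, in every cylinder compactly contained in $D$, it lies above each continuous solution that it dominates on the parabolic boundary. \emph{Subparabolic} functions are defined symmetrically. For a positive $f\in C(\partial D)$, set
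\begin{align*}
\uH f&=\inf\big\{v: v>0\text{ superparabolic},\ \liminf v\ge f\text{ on }\partial D\big\},\\
\lH f&=\sup\big\{u: u\ge0\text{ subparabolic and bounded},\ \limsup u\le f\text{ on }\partial D\big\}.
\end{align*}
The members of these two families are called upper and lower functions, and $f$ is \emph{resolutive} if $\uH f=\lH f$.

For the heat equation, three facts hold in every bounded open set (see \cite{Wa}):
\begin{itemize}
\item[(a)] a solution that is continuous up to the boundary is determined by its values on the parabolic boundary;
\item[(b)] the comparison principle $\lH f\le\uH f$ holds;
\item[(c)] every continuous $f$ is resolutive (Wiener's theorem).
\end{itemize}
For the $p$-parabolic equation, (a) and (b) go back to \cite{KiL}, and resolutivity is treated in the recent work \cite{AP}. In both equations one can add a constant to a solution, and so make a boundary inequality strict.

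This is not possible for \eqref{eq}, and much less is known. Kinnunen, Lindqvist and Lukkari \cite{KLL} proved Wiener's theorem for the porous medium equation in cylinders. Abdulla obtained existence in a large class of noncylindrical domains \cite{Ab1}, and uniqueness when the lateral boundary satisfies a one-sided H\"older condition in time with a suitable exponent larger than $1/2$ \cite{Ab2}. Avelin and Lukkari \cite{AL} proved a comparison principle in the complement of a compact subset of a cylinder, for a supersolution defined in the whole cylinder. In arbitrary open sets, Bj\"orn, Bj\"orn, Gianazza and Siljander \cite{BBGS} established comparison under a \emph{strict} inequality at the boundary. Lacking the non-strict version, they had to work with two kinds of Perron solutions. To our knowledge, the validity of (a), (b) and (c) in general domains has remained open.

We show that all three statements are false. The reason is unrelated to the degeneracy at $u=0$ or to irregular boundary points. Given a positive continuous function $R$ on $[0,T]$, we write
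\[
D_R=\{(t,x):0<t<T,\ |x|<R(t)\},
\]
and we denote by $\partial_pD_R$ the part of $\partial D_R$ where $t=0$ or $|x|=R(t)$.

\begin{theorem}\label{main}
Assume that $\phi''(u_*)\ne0$ for some $u_*\in I$, and let $T,\eta>0$. There exist $R:[0,T]\to(1,3)$ and $f\in C(\partial_pD_R)$, with
\[
|R(t)-R(s)|\le\eta|t-s|^{1/2}\quad\forall s,t\in[0,T],
\]
such that the problem
\begin{equation}\label{pb}
\begin{cases}
u_t-\Delta\phi(u)=0&\text{in }D_R,\\
u=f&\text{on }\partial_pD_R
\end{cases}
\end{equation}
has a continuum of solutions $u\in C^\infty(D_R)\cap C(\overline{D_R})$ satisfying $|u-u_*|\le\eta$.
\end{theorem}

Thus the linear equations are the only ones of the form \eqref{eq} for which (a) holds in all domains. The exponent $1/2$ cannot be increased (Proposition~\ref{sharp}). For Perron's method we deduce the following

\begin{corollary}\label{perron}
Let $\phi(u)=u^m$, $m>1$. There exist a domain $D_R$ with $R\in C^{1/2}$ and a positive $f\in C(\partial D_R)$ such that $\lH f>\uH f$ at some point of $D_R$.
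\end{corollary}

Our second result says that, in any given set, such data are exceptional.

\begin{theorem}\label{resol}
Let $\phi(u)=u^m$, $m>1$, let $D$ be any bounded open set, and let $f\in C(\partial D)$ be positive.
\begin{itemize}
\item[(i)] If $f$ is the restriction of a smooth function, then $f$ is resolutive.
\item[(ii)] The function $f+c$ is resolutive for all but countably many $c>0$. Moreover, the resolutive data contain a dense $G_\delta$ subset of $C(\partial D;(0,\infty))$.
\end{itemize}
\end{theorem}

We do not treat data that vanish somewhere on $\partial D$.

\medskip
Our use of truncations in the proof of Theorem~\ref{resol} is related to the work of Petitta, Ponce and Porretta \cite{PPP} on equations with diffuse measure data. There a solution is described through truncations which solve the equation up to a defect of small mass. The defect is controlled by capacitary estimates for truncated potentials, in the spirit of Pierre \cite{Pi}, and the conclusion comes from an $L^1$-contraction, which only sees the mass of the defect. We need the following form of this contraction, where $D(t)=\{x:(t,x)\in D\}$.

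\begin{theorem}\label{contr}
Let $u,v$ be functions on $D$ with values in a compact subset of $I$, such that $\nabla u,\nabla v\in L^2_{\rm loc}(D)$, $u-v$ is upper semicontinuous, and
\[
\cL u-\cL v\le g\quad\text{in }\mathcal D'(D),\qquad g\in L^1(D).
\]
Assume that $\limsup(u-v)\le0$ at each point of $\partial D$ with $t_1<t<t_2$. If at least one of $\nabla u$, $\nabla v$ belongs to $L^2(D)$, then for almost all $s<t$ in $(t_1,t_2)$,
\[
\int_{D(t)}(u-v)^+dx\le\int_{D(s)}(u-v)^+dx+\|g^+\|_{L^1(D)}.
\]
\end{theorem}

The proof uses the classical test function of Artola \cite{Ar} and Chipot and Rodrigues \cite{CR}. By Theorem~\ref{main}, the finite energy assumption cannot be removed.

To prove Theorem~\ref{resol} we trap the Perron solutions between two nonlinear potentials. Truncations of the difference of these potentials then serve as cut-off functions at $\partial D$.

To prove Theorem~\ref{main} we work with subsolutions and supersolutions up to a defect of small mass. Kaufman and Wu \cite{KW} used lacunary $C^{1/2}$ curves to produce singular caloric measures. Near a boundary of this kind, the way in which oscillating data are averaged depends on the diffusivity, and in \eqref{eq} the diffusivity depends on the solution. We choose the oscillations so that a larger solution sees a larger average. A subsolution and a supersolution can then keep their distance in the interior while their boundary values are brought together. The oscillations are added one at a time, at higher and higher frequencies, as in the scheme of Nash \cite{Na}. Their cumulative effect is governed by Burgers' equation.

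\medskip
In Section 2 we prove Theorem~\ref{contr}. Section 3 contains the proofs of Theorem~\ref{main} and Corollary~\ref{perron}, and Section 4 that of Theorem~\ref{resol}. In Section 5 we show that uniqueness is restored when the data or the boundary are more regular. We freely use the classical existence theory and the interior estimates for uniformly parabolic quasilinear equations \cite{LSU}.

\section{The contraction estimate: proof of Theorem~\ref{contr}}

For $\delta>0$ we fix, once and for all, a smooth convex function $\beta_\delta$ such that
\[
\beta_\delta=0\text{ on }(-\infty,\delta],\qquad\beta_\delta'=1\text{ on }[3\delta,\infty),\qquad0\le\beta_\delta''\le1/\delta.
\]
In particular $|\beta_\delta(s)-s^+|\le3\delta$.

Let $u,v$ take values in a compact subset of $I$, and set $z=u-v$, $G=\nabla\phi(u)-\nabla\phi(v)$. Since $G=\phi'(u)\nabla z+(\phi'(u)-\phi'(v))\nabla v$, Young's inequality gives
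\begin{equation}\label{coer}
G\cdot\nabla z\ge c|\nabla z|^2-Cz^2|\nabla v|^2,\qquad
\beta_\delta''(z)\,G\cdot\nabla z\ge-C\delta|\nabla v|^2.
\end{equation}
The same inequalities hold with $\nabla u$ in place of $\nabla v$.

We also need a chain rule. Let $z$ be bounded, let $\nabla z,G\in L^2_{\rm loc}(D)$, and suppose that $z_t-\dive G\le g\in L^1(D)$. Then, for every smooth nondecreasing $\beta$,
\begin{equation}\label{chain}
\beta(z)_t-\dive(\beta'(z)G)+\beta''(z)\,G\cdot\nabla z\le\beta'(z)g\quad\text{in }\mathcal D'(D).
\end{equation}
To see this, mollify the inequality in $(t,x)$, multiply by $\beta'$ of the mollified function, and pass to the limit.

\begin{proof}[Proof of Theorem~\ref{contr}]
Let $z$ and $G$ be as in \eqref{coer}, and let $0\le\eta\in C_c^\infty(t_1,t_2)$. The set $\{z\ge\delta,\ t\in\supp\eta\}$ is compact in $D$. Hence $\eta(t)$ is an admissible test function in \eqref{chain} with $\beta=\beta_\delta$. If, say, $\nabla v\in L^2(D)$, we obtain from \eqref{coer}
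\[
-\int_D\eta'\beta_\delta(z)\le\|\eta\|_\infty\Big(\|g^+\|_{L^1(D)}+C\delta\int_D|\nabla v|^2\Big).
\]
Let $\delta\to0$, and then let $\eta$ approximate the characteristic function of $(s,t)$.
\end{proof}

\section{Boundary layers and the nonuniqueness result}

We begin by normalizing the equation. Let $\lambda=-2\phi'(u_*)/\phi''(u_*)$, and define $w$ and $b$ by
\[
\phi(u)=\phi(u_*)+\lambda\phi'(u_*)\,w,\qquad u=u_*+\lambda\, b(w).
\]
After multiplying the time variable by $\phi'(u_*)$, equation \eqref{eq} becomes
\begin{equation}\label{P}
\cP w:=b(w)_t-\Delta w=0,\qquad b(0)=0,\quad b'(0)=1,\quad b''(0)=2.
\end{equation}
It suffices to prove Theorem~\ref{main} for \eqref{P}, with solutions close to $0$. We may therefore modify $b$ outside a neighborhood of $0$, so that $b\in C^\infty(\RR)$, $\frac34\le b'\le\frac54$ and $b''$ is bounded. We set $k=\sqrt{b'}$. Then $k>\frac34$ and $k'(0)=1$.

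Let $R:[0,T]\to(1,3)$ and $g:[0,T]\to\RR$ be smooth. For $w\in C^\infty([0,T]\times\RR^N)$, radial in $x$, define
\[
J^\pm(w,R)=\int_{B_{R(T)}}b(w(T,x))\,dx\mp\int_{B_{R(0)}}b(w(0,x))^\pm dx\mp\int_{D_R}(\cP w)^\pm dxdt,
\]
where $s^\pm=\max\{\pm s,0\}$, and
\begin{align*}
M^+(R,g)&=\sup\{J^+(w,R):\ w\le g\text{ on }|x|=R(t)\},\\
M^-(R,g)&=\inf\{J^-(w,R):\ w\ge g\text{ on }|x|=R(t)\}.
\end{align*}
Thus a competitor for $M^+$ need not be a subsolution, but it is charged with the mass of its defect. Both $M^+$ and $M^-$ are nondecreasing in $g$.

\begin{lemma}\label{mass}
Let $U\in C^\infty(D_R)\cap C(\overline{D_R})$ solve $\cP U=0$. If $U\ge g$ on $|x|=R(t)$, then
\[
\int_{B_{R(T)}}b(U(T,x))\,dx\ge M^+(R,g)-\int_{B_{R(0)}}|b(U(0,x))|\,dx.
\]
If $U\le g$ on $|x|=R(t)$, then the left-hand side is at most $M^-(R,g)+\int_{B_{R(0)}}|b(U(0,x))|\,dx$.
\end{lemma}

\begin{proof}
Every competitor $w$ has finite energy in $D_R$. Apply Theorem~\ref{contr}, with $\phi=b^{-1}$, to the pair $b(w),b(U)$ in the first case and to $b(U),b(w)$ in the second. By continuity, the estimate holds with $s=0$ and $t=T$.
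\end{proof}

We next add one oscillation to the boundary and to the datum. Set
\begin{gather*}
\gamma(\theta)=\cos\theta-\sin\theta,\\
E_1(\theta,r)=e^{-r}\cos(\theta-r),\qquad E_2(\theta,r)=e^{-\sqrt2r}\sin(2\theta-\sqrt2r).
\end{gather*}
Both $E_1$ and $E_2$ solve $2E_\theta=E_{rr}$. Given $\sigma,\ell>0$ and a smooth function $f(t)$, we write $\theta=2t/\ell^2$ and
\begin{equation}\label{osc}
R_\ell(t)=R(t)-\sigma\ell\gamma(\theta),\qquad
\omega_\ell(t)=E_1\big(\theta,\sigma k(f(t))\gamma(\theta)\big).
\end{equation}
Note that $|\omega_\ell|\le2$ when $\sigma$ is small.

\begin{lemma}\label{one}
There exists $C_0\ge10$, depending only on $b$, with the following property. Let $\sigma,\rho,s\in(0,1/C_0]$, and let $f,g,A\in C^\infty([0,T])$ satisfy $|f|,|g|\le\rho$ and $|A|\le s$. Set
\[
g_\ell=g+A\omega_\ell-\sigma A(g-f),\qquad
e=C_0\big(\sigma(\sigma+\rho)s\|g-f\|_\infty+s^2\big).
\]
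Then
\[
\liminf_{\ell\to0}M^+(R_\ell,g_\ell+e)\ge M^+(R,g),\qquad
\limsup_{\ell\to0}M^-(R_\ell,g_\ell-e)\le M^-(R,g).
\]
\end{lemma}

The term $-\sigma A(g-f)$ is the effect of the nonlinearity. It is essential that $R_\ell$ and $\omega_\ell$ do not depend on $g$ or $A$, and that $C_0$ does not depend on any derivative of the data.

\begin{proof}
We treat $M^+$. In this proof $C$ denotes constants depending only on $b$. Constants denoted by $C'$ may depend on everything except $\ell$.

Let $w$ be a competitor for $M^+(R,g)$, and put $y=(R(t)-|x|)/\ell$. We shall use competitors of the form
\[
w_\ell=w+\zeta(x)\,W(t,\theta,y),
\]
where $\zeta$ is smooth and radial, $\zeta=0$ for $|x|\le\frac14$ and $\zeta=1$ for $|x|\ge\frac12$. The profile $W$ and its derivatives up to order two will be bounded by $C'e^{-y/2}$ for $y\ge-1$. Therefore $\cP w_\ell-\cP w\to0$ uniformly on $\{|x|\le\frac12\}$, and $w_\ell-w\to0$ in $L^1(\{y\ge-1\})$ at each fixed time. For $|x|\ge\frac12$ we have
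\begin{multline}\label{resid}
\cP w_\ell-\cP w=\frac{2b'(w_\ell)W_\theta-W_{yy}}{\ell^2}
+\Big(b'(w_\ell)R'+\frac{N-1}{|x|}\Big)\frac{W_y}\ell\\
+b'(w_\ell)W_t+\big(b'(w_\ell)-b'(w)\big)w_t.
\end{multline}

\step{1}{Reduction to competitors with trace $g$.}
Let $d(t)\ge0$ be the value of $g-w$ on $|x|=R(t)$, and take $W=d(t)e^{-y}$. Then $w_\ell=g$ on $|x|=R(t)$. The first two terms in \eqref{resid} add up to at most $de^{-y}(-\ell^{-2}+C'\ell^{-1})$, which is nonpositive for small $\ell$. The last two are bounded by $C'e^{-y}$, whose integral over $D_R$ tends to $0$. Hence $\liminf J^+(w_\ell,R)\ge J^+(w,R)$. From now on we may assume that $w=g$ on $|x|=R(t)$, so that
\begin{equation}\label{near}
|w-g|\le C'\ell|y|\quad\text{for }y\ge-1.
\end{equation}

\step{2}{The oscillating layer creates no new defect.}
Write $k_1=k(g(t))$ and $k_0=k(f(t))$, and take
\[
W=A\big[E_1(\theta,k_1y)-\sigma(k_1-k_0)E_2(\theta,k_1y)\big]+Ks^2e^{-y/2}.
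\]
The constant $K$ is fixed below, and we shall take $C_0\ge K$, so that $Ks\le1$. Since $k_1^2=b'(g)$,
\[
2b'(g)W_\theta-W_{yy}=-\tfrac14Ks^2e^{-y/2}.
\]
In $D_{R_\ell}$ we have $y>\sigma\gamma(\theta)\ge-1$. There $|W|+|W_\theta|\le Cse^{-y/2}$, with $C$ independent of $K$, and $|yW_\theta|\le Ce^{-y/2}$. By \eqref{near},
\[
|b'(w_\ell)-b'(g)|\le Cs+C'\ell|y|.
\]
It follows from \eqref{resid} that, for some $C_1$ depending only on $b$,
\[
\cP w_\ell-\cP w\le\Big[\Big(C_1-\frac K4\Big)\frac{s^2}{\ell^2}+\frac{C'}\ell\Big]e^{-y/2}\quad\text{in }D_{R_\ell}\cap\{|x|\ge\tfrac12\}.
\]
Choose $K=4C_1+4$. The right-hand side is then negative for small $\ell$. Since $R_\ell\to R$ uniformly, we conclude that
\begin{equation}\label{Jl}
\liminf_{\ell\to0}J^+(w_\ell,R_\ell)\ge J^+(w,R).
\end{equation}

\step{3}{The new trace.}
On $|x|=R_\ell(t)$ we have $y=\sigma\gamma(\theta)$. Observe that
\[
\partial_rE_1(\theta,r)=-\gamma(\theta)+O(r),\qquad E_2(\theta,r)=\sin2\theta+O(r),\qquad\gamma(\theta)^2=1-\sin2\theta.
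\]
By the mean value theorem,
\begin{align*}
E_1(\theta,k_1\sigma\gamma)&=\omega_\ell-\sigma(k_1-k_0)\big(1-\sin2\theta+O(\sigma)\big),\\
\sigma(k_1-k_0)E_2(\theta,k_1\sigma\gamma)&=\sigma(k_1-k_0)\big(\sin2\theta+O(\sigma)\big).
\end{align*}
The terms containing $\sin2\theta$ cancel in $W$. Moreover $k_1-k_0=(g-f)(1+O(\rho))$, because $k'(0)=1$. All the implied constants depend only on $b$. Using \eqref{near}, we get
\[
w_\ell\le g_\ell+C\sigma(\sigma+\rho)s\|g-f\|_\infty+2Ks^2+C'\ell\quad\text{on }|x|=R_\ell(t).
\]
If $C_0\ge\max\{C,3K\}$ and $\ell$ is small, then $w_\ell$ is a competitor for $M^+(R_\ell,g_\ell+e)$. The claim follows from \eqref{Jl}.

For $M^-$ the proof is the same, with $d\le0$ in Step 1 and with $-K$ in place of $K$.
\end{proof}

We now fix $\sigma$ and $\rho$ such that
\begin{equation}\label{small}
2C_0(\sigma+\rho)\le\tfrac1{48}.
\end{equation}
They can be taken as small as we wish. Given $\kappa>0$, we call a triple $(R,g^+,g^-)$ of smooth functions \emph{separated} if $1<R<3$ and
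\[
M^+(R,g^+)>2\kappa,\qquad M^-(R,g^-)<-2\kappa.
\]
A triple remains separated if $g^+$ is increased or $g^-$ is decreased. The next result shows that the gap $g^+-g^-$ can also be made smaller.

\begin{proposition}\label{half}
Let $(R,f+\eps,f-\eps)$ be separated, where $\eps>0$ and $\|f\|_\infty+2\eps\le\rho$. Given $\ell_0>0$, there exists a separated triple $(\tilde R,\tilde f+\frac\eps2,\tilde f-\frac\eps2)$ such that
\[
\|\tilde f-f\|_\infty\le2\eps,\qquad
\tilde R(t)=R(t)-\sigma\sum_{j=1}^n\ell_j\gamma(2t/\ell_j^2),\qquad0<\ell_j\le\ell_{j-1}/2.
\]
\end{proposition}

\begin{proof}
We split the proof into two steps.

\step{1}{Two profiles for Burgers' equation.}
Let $\Psi$ be a smooth odd function with $0\le\Psi'\le1$, $\Psi(r)=r$ for $|r|\le1$, and $\Psi'(r)=0$ for $|r|\ge\frac{25}{24}$. For $S\in\RR$ and $1\le\tau\le4$, set
\[
V^\pm(S,\tau)=\Psi\Big(\frac{S\pm1}\tau\Big)\pm\frac{\tau-1}{12}.
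\]
These functions have bounded first and second derivatives, and
\begin{equation}\label{V1}
|V^\pm|\le2,\quad0\le V_S^\pm\le1,\quad V^\pm(0,1)=\pm1,\quad V^+(S,4)-V^-(S,4)\le1.
\end{equation}
With $r=(S+1)/\tau$ we compute
\[
V^+_\tau+V^+V^+_S=\frac1{12}+\frac{\Psi'(r)}\tau\Big(\Psi(r)-r+\frac{\tau-1}{12}\Big).
\]
We have $|\Psi(r)-r|\le\frac1{24}$ on $\supp\Psi'$, and $V^-(S,\tau)=-V^+(-S,\tau)$. Hence
\begin{equation}\label{V2}
\pm\big(V^\pm_\tau+V^\pm V^\pm_S\big)\ge\tfrac1{24}.
\end{equation}

\step{2}{The iteration.}
Let $n$ be a large integer, and put
\[
\delta=3/n,\qquad h=\delta/(\sigma\eps),\qquad\tau_j=1+j\delta.
\]
We construct smooth functions $R_j(t)$ and $S_j(t)$, for $0\le j\le n$, such that
\[
(R_j,g_j^+,g_j^-)\text{ is separated, where }g_j^\pm=f+\eps V^\pm(S_j,\tau_j).
\]
Note that $|g_j^\pm|\le\rho$. By \eqref{V1} we can start with $R_0=R$ and $S_0=0$.

Given $R_j$ and $S_j$, apply Lemma~\ref{one} once for each sign, with
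\[
R=R_j,\qquad g=g_j^\pm,\qquad A=\eps hV^\pm_S(S_j,\tau_j),\qquad s=\eps h.
\]
Here $s\le1/C_0$ if $n$ is large. The functions given by the lemma are
\[
g_\ell^\pm=g_j^\pm+\eps hV_S^\pm\omega_\ell-\eps\delta V^\pm V_S^\pm,
\]
where $V^\pm$ and its derivatives are evaluated at $(S_j,\tau_j)$. By \eqref{small}, in both cases
\[
e\le\eps\delta/48+C_0\eps^2h^2.
\]
Set $R_{j+1}=(R_j)_\ell$ and $S_{j+1}=S_j+h\omega_\ell$, as in \eqref{osc}. Since $\delta\le h$, Taylor's formula and \eqref{V2} give
\[
\pm(g^\pm_{j+1}-g^\pm_\ell)\ge\pm\eps\delta\big(V_\tau^\pm+V^\pm V_S^\pm\big)-C\eps h^2\ge\eps\delta/24-C\eps h^2,
\]
with $C$ depending only on $\Psi$. Now $h^2/\delta\to0$ as $n\to\infty$. We can thus fix $n$, independently of $j$ and $\ell$, so that the right-hand side is at least $e$. By Lemma~\ref{one} and the monotonicity of $M^\pm$, the new triple is separated for every sufficiently small $\ell=\ell_{j+1}$.

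Finally, take $\tilde R=R_n$ and $\tilde f=\frac12(g_n^++g_n^-)$. Since $\tau_n=4$, \eqref{V1} yields $g_n^+\le\tilde f+\frac\eps2$, $g_n^-\ge\tilde f-\frac\eps2$ and $|\tilde f-f|\le2\eps$.
\end{proof}

To pass to the limit we need a standard boundary estimate, whose short proof we include.

\begin{lemma}\label{equi}
There exists $c=c(N)>0$ with the following property. Assume that $R\ge1$ and $|R(t)-R(s)|\le c|t-s|^{1/2}$. If $U\in C^\infty(D_R)\cap C(\overline{D_R})$ solves $\cP U=0$, then at the points of $\partial_pD_R$ it has a modulus of continuity that depends only on $N$, on $\|U\|_\infty$ and on the modulus of continuity of $U|_{\partial_pD_R}$.
\end{lemma}

\begin{proof}
We have $U_t=a\Delta U$ with $\frac12\le a\le2$. At a point $(0,x_0)$ one uses the barrier $|x-x_0|^2+4Nt$.

Let $|x_0|=R(t_0)$, $\Lambda=4N+8$ and $c=1/(8\Lambda)$, and let $Q_r=\{|t-t_0|<r^2,\ |x-x_0|<r\}$. In $D_R\cap Q_r$, the function
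\[
Y=c+\frac{(x_0-x)\cdot x_0}{r|x_0|}
\]
takes values in $[0,2]$. Hence
\[
H=\frac{(t-t_0)^2}{r^4}+\frac{|x-x_0|^2}{r^2}+\Lambda\Big(Y-\frac{Y^2}4\Big)
\]
is nonnegative there, and $H_t-a\Delta H\ge(4a-2)/r^2\ge0$. Moreover $H\ge1$ on $\overline{D_R}\cap\partial Q_r$, and $H\le\frac12$ in $D_R\cap Q_{cr}$. The maximum principle gives
\[
\sup_{D_R\cap Q_{cr}}|U-U(t_0,x_0)|\le\tfrac12\sup_{D_R\cap Q_r}|U-U(t_0,x_0)|+\operatorname*{osc}_{\partial_pD_R\cap\overline{Q_r}}U,
\]
and the conclusion follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We take $\sigma$ so small that, besides \eqref{small}, $12\sigma\le c(N)$. Let $\eps_i=2^{-i}\rho/4$.

\step{1}{The domain and the datum.}
Let $w$ solve $\cP w=0$ in $(0,T)\times B_2$ with zero initial value and smooth lateral value $g(t)$, where $0\le g\le\eps_0$, $g=0$ near $t=0$ and $g(T)=\eps_0$. Then $w$ is nonnegative, radial and smooth up to the boundary. Extending it smoothly, we see that $M^+(2,\eps_0)>0$. Similarly $M^-(2,-\eps_0)<0$. We fix $\kappa>0$ such that the constant triple $(2,\eps_0,-\eps_0)$ is separated.

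Starting from $R_0=2$ and $f_0=0$, Proposition~\ref{half} produces separated triples
\[
(R_i,f_i+\eps_i,f_i-\eps_i),\qquad\|f_{i+1}-f_i\|_\infty\le2\eps_i.
\]
Its hypothesis holds at each stage, because $\|f_i\|_\infty\le\rho-4\eps_i$. We choose the scales so that, listed in order of appearance, they form a single sequence with $\ell_1\le\frac12$ and $\ell_{j+1}\le\ell_j/2$. Then
\[
|R_i(t)-R_i(s)|\le3\sigma\sum_j\min\Big\{\ell_j,\frac{|t-s|}{\ell_j}\Big\}\le12\sigma|t-s|^{1/2}.
\]
Moreover $R_i\to R$ and $f_i\to f_\infty$ uniformly, with $|R-2|\le2\sigma$.

For $\nu\in[-1,1]$ set
\[
F_i^\nu(t,x)=(f_i(t)+\nu\eps_i)\,\xi\big(|x|/R_i(t)\big),\qquad F(t,x)=f_\infty(t)\,\xi\big(|x|/R(t)\big).
\]
Here $\xi$ is smooth, $0\le\xi\le1$ and $\xi(1)=1$. We take its support so close to $1$ that
\begin{equation}\label{init}
\int_{B_{R_i(0)}}|b(F_i^\nu(0,x))|\,dx\le\kappa\quad\text{for all $i$ and $\nu$}.
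\end{equation}
The functions $F^\nu_i$ are bounded by $\rho$ and equicontinuous. They converge to $F$ uniformly in $(t,x,\nu)$.

\step{2}{The solutions.}
Since $R_i$ is smooth, the change of variables $x=R_i(t)x'$ and the classical theory provide a solution $U_i^\nu\in C^\infty(D_{R_i})\cap C(\overline{D_{R_i}})$ of $\cP U=0$ with boundary values $F_i^\nu$. It satisfies $|U_i^\nu|\le\rho$, and it is unique by Proposition~\ref{lip} below. By uniqueness, Lemma~\ref{equi} and the interior estimates, the function
\[
m_i(\nu)=\int_{B_{R_i(T)}}b(U_i^\nu(T,x))\,dx
\]
is continuous on $[-1,1]$. By Lemma~\ref{mass} and \eqref{init}, $m_i(1)>\kappa$ and $m_i(-1)<-\kappa$.

Fix $\mu\in[-\kappa,\kappa]$, and choose $\nu_i$ with $m_i(\nu_i)=\mu$. Along a subsequence, $U_i^{\nu_i}$ converges with all its derivatives, locally uniformly in $\{0<t\le T,\ |x|<R(t)\}$, to a solution $U^\mu$ with $|U^\mu|\le\rho$. By Lemma~\ref{equi}, $U^\mu\in C(\overline{D_R})$ and $U^\mu=F$ on $\partial_pD_R$. By dominated convergence,
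\[
\int_{B_{R(T)}}b(U^\mu(T,x))\,dx=\mu.
\]
The solutions $U^\mu$ are therefore pairwise distinct, while $R$ and $F$ do not depend on $\mu$. Since $\sigma$ and $\rho$ are arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{perron}]
Apply Theorem~\ref{main} with $u_*=1$ and $\eta=\frac12$. Let $u_1,u_2$ be solutions of \eqref{pb} with $u_2>u_1$ at some point of $D_R$, and let $f=u_1$ on all of $\partial D_R$. Fix $\tau<T$. The function equal to $u_1$ for $t\le\tau$ and to $2$ for $t>\tau$ is an upper function for $f$. The function equal to $u_2$ for $t\le\tau$ and to $\frac14$ for $t>\tau$ is a lower function. As $\tau$ is arbitrary, $\uH f\le u_1$ and $\lH f\ge u_2$ in $D_R$.
\end{proof}

\section{Truncated potentials and resolutivity}

In this section $\phi(u)=u^m$ with $m>1$. We use the following known facts (see \cite{KL,KLL,BBGS}).
\begin{itemize}
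\item[(F1)] A superparabolic function $v$ with values in a compact subset of $(0,\infty)$ satisfies $\nabla v\in L^2_{\rm loc}$ and $\cL v\ge0$, and it coincides everywhere with its essential lower limit. Conversely, continuous weak supersolutions are superparabolic. The symmetric statements hold for subparabolic functions.
\item[(F2)] The functions $\uH f$ and $\lH f$ are continuous solutions of \eqref{eq}. In particular, they are smooth where they are positive.
\end{itemize}

Let $f$ be as in Theorem~\ref{resol}(i). We may assume that $\overline D\subset Q=(0,T)\times B$ for a ball $B$. Modifying $f$ away from $\partial D$, we may also assume that it is smooth and positive on $\overline Q$, and constant outside a compact subset of $Q$. Fix $\mu\in C_c^\infty(Q)$ with $\mu\ge|\cL f|$. In the next two lemmas we modify $\phi$ outside a neighborhood of $[\min f,\max f]$, so that it is smooth on $\RR$ and $\phi'$ lies between two positive constants.

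\begin{lemma}\label{pot}
There exist bounded functions $\underline v,\overline v\in C^\infty(D)$, with gradients in $L^2(D)$, such that
\[
\underline v\le f\le\overline v,\qquad\cL\underline v=-\mu,\qquad\cL\overline v=\mu\quad\text{in }D.
\]
Moreover, there exist $0\le P_j\in C_c^\infty(D)$, smooth vector fields $F_j$ and a constant $C$ such that
\begin{equation}\label{Pj}
(P_j)_t\le\dive F_j+C,\qquad P_j\to p:=\overline v-\underline v\quad\text{pointwise in }D,
\end{equation}
and such that $(\nabla P_j)$ and $(F_j)$ converge strongly in $L^2(D)$.
\end{lemma}

\begin{proof}
We split the proof into two steps.

\step{1}{Equations with absorption.}
Choose $0\le\xi_j\le1$ with $1-\xi_j\in C_c^\infty(D)$, such that $\xi_j$ vanishes on any given compact subset of $D$ for large $j$. For $\Lambda_j>0$, let $v_j\in C^\infty(\overline Q)$ solve
\[
\cL v_j+\Lambda_j\xi_j\big(\phi(v_j)-\phi(f)\big)=\mu\quad\text{in }Q,
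\]
with $v_j=f$ on the parabolic boundary. By comparison, $f\le v_j\le\max f+T\|\mu\|_\infty$. Hence $q=\phi(v_j)-\phi(f)$ satisfies
\[
0\le q\le C_1,\qquad\frac{q_t}{\phi'(v_j)}-\Delta q+\Lambda_j\xi_jq\le C_1,
\]
with $C_1$ independent of $j$ and $\Lambda_j$.

Take $0\le\chi_j\in C_c^\infty(D)$ equal to $1$ on $\supp(1-\xi_j)$. Suppose that $q-C_1\chi_j-1/j$ has a positive maximum. At the maximum point $\chi_j<1$, hence $\xi_j=1$, and the inequality above bounds $\Lambda_j/j$ by a constant that does not depend on $\Lambda_j$. We fix $\Lambda_j$ larger than this bound allows. Then $p_j=v_j-f$ satisfies
\begin{equation}\label{out}
0\le p_j\le\delta_j:=C_2/j\quad\text{outside }\supp\chi_j.
\end{equation}

\step{2}{Truncation.}
With $G_j=\nabla\phi(v_j)-\nabla\phi(f)$ we have $(p_j)_t-\dive G_j\le2\mu$. Multiplying by $p_j$ and using \eqref{coer}, we see that $\nabla p_j$ and $G_j$ are bounded in $L^2(Q)$. By the interior estimates, a subsequence of $(v_j)$ converges locally smoothly in $D$ to a function $\overline v$ with the required properties.

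By \eqref{out}, $\beta_{\delta_j}(p_j)\in C_c^\infty(D)$. By \eqref{chain} and \eqref{coer},
\[
\beta_{\delta_j}(p_j)_t\le\dive\big(\beta'_{\delta_j}(p_j)G_j\big)+2\mu+C\delta_j|\nabla f|^2.
\]
Also, $\beta_{\delta_j}(p_j)\to\overline v-f$ pointwise in $D$.

We construct $\underline v$ in the same way, with right-hand side $-\mu$ and with $p_j=f-v_j$. Adding the two sequences of truncations, we obtain \eqref{Pj} with $(\nabla P_j,F_j)$ bounded in $L^2(D)$. The conditions \eqref{Pj} are preserved when the $j$-th pair is replaced by a convex combination of later ones. Strong convergence is therefore achieved by Mazur's lemma.
\end{proof}

The next lemma says that a function lying below $p$ can be treated as if it were nonpositive on $\partial D$.

\begin{lemma}\label{cut}
Let $\delta>0$.
\begin{itemize}
\item[(i)] If $h\in C^\infty(D)$ is a bounded solution of \eqref{eq}, then $\nabla h\in L^2(\{p>\delta\})$.
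\item[(ii)] Let $z$ and $G$ be smooth in $D$, with $z$ and $g:=z_t-\dive G$ bounded. Assume that $z\le p$ and that $\nabla z,G\in L^2(\{p>\delta\})$. Then
\begin{equation}\label{glob}
-\int_D\eta'\beta(z)+\int_D\eta\,\beta''(z)\,G\cdot\nabla z\le\int_D\eta\,\beta'(z)g
\end{equation}
for every smooth $\eta=\eta(t)\ge0$ on $[0,T]$ and every smooth convex $\beta$ vanishing on $(-\infty,\delta]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi$ be smooth and nondecreasing, with $\psi=0$ near $0$ and $\psi=1$ on $[\delta,\infty)$. Set $\theta_j=\psi(P_j)\in C_c^\infty(D)$. At each point of $\{p>\delta\}$ we have $\theta_j=1$ and $\psi'(P_j)=\psi''(P_j)=0$ for large $j$.

(i) Multiplying the equation by $h\theta_j^2$ and using \eqref{Pj}, we get
\begin{multline*}
\int_D\phi'(h)\big(|\nabla h|^2\theta_j^2+2h\theta_j\nabla h\cdot\nabla\theta_j\big)=\int_Dh^2\theta_j\psi'(P_j)(P_j)_t\\
\le-\int_DF_j\cdot\nabla\big(h^2\theta_j\psi'(P_j)\big)+C.
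\end{multline*}
By Young's inequality, $\int_D|\nabla h|^2\theta_j^2\le C\int_D(1+|F_j|^2+|\nabla P_j|^2)$. We conclude by Fatou's lemma.

(ii) Test \eqref{chain} with $\eta\theta_j$. We obtain \eqref{glob} with a factor $\theta_j$ in each integral, and with the additional term
\[
\int_D\eta\,\psi'(P_j)\big(\beta(z)(P_j)_t-\beta'(z)G\cdot\nabla P_j\big)
\]
on the right-hand side. Since $\eta\psi'(P_j)\beta(z)\ge0$, it follows from \eqref{Pj} that this term is at most
\[
\int_D\eta\Big[\psi'(P_j)\Big(C\beta(z)-\beta'(z)\big(F_j\cdot\nabla z+G\cdot\nabla P_j\big)\Big)-\psi''(P_j)\beta(z)F_j\cdot\nabla P_j\Big].
\]
The integrand vanishes outside $\{z>\delta\}\subset\{p>\delta\}$, so it tends to zero pointwise. It is equi-integrable, because $F_j$ and $\nabla P_j$ converge strongly in $L^2$. By Vitali's theorem the integral tends to zero. The other terms pass to the limit by dominated convergence.
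\end{proof}

\begin{proof}[Proof of Theorem~\ref{resol}]
We divide the proof into three steps.

\step{1}{The Perron solutions lie between $\underline v$ and $\overline v$.}
Set $\underline u=\max\{\underline v,\min f\}$ and $\overline u=\min\{\overline v,\max f\}$. These functions take values in $[\min f,\max f]$ and have finite energy. They are, respectively, a continuous subsolution and a continuous supersolution of the original equation. Since $\underline u\le f\le\overline u$, they are a lower and an upper function for $f$.

Let $v$ be any upper function. Then $\min\{v,\max f\}$ is an upper function too, and it is bounded away from zero by lower semicontinuity. Apply Theorem~\ref{contr} to $\underline u$ and this function, with $t_1<0$ and $t_2=T$. Together with (F1), it gives $\underline u\le v$ in $D$. In the same way, replacing a lower function $u$ by $\max\{u,\min f\}$, we get $u\le\overline u$. Hence both $\uH f$ and $\lH f$ lie between $\underline u$ and $\overline u$. By (F2), they are smooth solutions.

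\step{2}{Proof of (i).}
Let $h$ be one of the two Perron solutions. Since $h-f\le p$, Lemma~\ref{cut} applies with $z=h-f$, $G=\nabla\phi(h)$ and $g=-f_t$. Take $\eta=1$, and take $\beta$ with $0\le\beta''\le1$ and $\beta''=1$ on $[2\delta,\infty)$. Since $G\cdot\nabla z\ge c|\nabla h|^2-C$, we obtain
\[
\int_{\{h-f>2\delta\}}|\nabla h|^2\le C,
\]
with $C$ independent of $\delta$. The same argument applies to $f-h$, and $\nabla h=\nabla f$ a.e.\ on $\{h=f\}$. Thus $\nabla h\in L^2(D)$.

Now let $h_1,h_2$ be the two Perron solutions, in either order. Since $h_1-h_2\le p$, we can use \eqref{glob} with $z=h_1-h_2$, $G=\nabla\phi(h_1)-\nabla\phi(h_2)$, $g=0$, $\beta=\beta_\delta$ and $\eta=T-t$. By \eqref{coer},
\[
\int_D\beta_\delta(h_1-h_2)\le C\delta\int_D|\nabla h_2|^2.
\]
Letting $\delta\to0$ gives $h_1\le h_2$. Therefore $\uH f=\lH f$.

\step{3}{Proof of (ii).}
Let $0<f_1<f_2$ be continuous on $\partial D$. Inserting a smooth function between them and using (i), we find
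\[
\max\{\uH f_1,\lH f_1\}\le\min\{\uH f_2,\lH f_2\}.
\]
Thus, for any positive continuous $f$ and small $\eps>0$, both $\uH f$ and $\lH f$ lie between $\uH(f-\eps)$ and $\uH(f+\eps)$. Being continuous, they coincide whenever
\[
\Gamma(f):=\inf_{0<\eps<\min f}\int_D\big(\uH(f+\eps)-\uH(f-\eps)\big)=0.
\]
The function $c\mapsto\int_D\uH(f+c)$ is nondecreasing, so $\Gamma(f+c)=0$ for all but countably many $c>0$. In particular, $\{\Gamma=0\}$ is dense. Finally, the monotonicity of $\uH$ shows that $\Gamma$ is upper semicontinuous for the uniform norm. Hence $\{\Gamma=0\}$ is a $G_\delta$ set.
\end{proof}

\section{The case of more regular data or boundaries}

Theorem~\ref{main} requires both a rough datum and a rough boundary. We return to a general $\phi$, and consider solutions with values in a compact subset of $I$.

\begin{proposition}\label{lip}
Let $D\subset\{t<T\}$ be a bounded open set, and let $f$ be a Lipschitz function. There is at most one solution $u\in C^\infty(D)\cap C(\overline D)$ of \eqref{eq} such that $u=f$ on $\partial D\cap\{t<T\}$.
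\end{proposition}

\begin{proof}
Apply \eqref{chain} to $z=\pm(u-f)$, $G=\pm\nabla\phi(u)$ and $g=\mp f_t$. Take $\beta$ convex, with $\beta=0$ on $(-\infty,\delta]$, $\beta''\le1$, and $\beta''=1$ on $[2\delta,\infty)$. Any smooth nonincreasing $\eta(t)\in[0,1]$ that vanishes near $T$ is an admissible test function. We obtain
\[
\int_{\{|u-f|>2\delta\}}\eta|\nabla u|^2\le C,
\]
with $C$ independent of $\eta$ and $\delta$. Hence $\nabla u\in L^2(D)$, and Theorem~\ref{contr} gives uniqueness.
\end{proof}

The last statement is a variant, for nondegenerate solutions, of the uniqueness theorem of Abdulla \cite{Ab2}. It shows that the exponent in Theorem~\ref{main} is optimal.

\begin{proposition}\label{sharp}
Let $R\in C^\alpha([0,T])$ be positive, with $\frac12<\alpha<1$. For every continuous $f$, problem \eqref{pb} has at most one solution in $C^\infty(D_R)\cap C(\overline{D_R})$.
\end{proposition}

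\begin{proof}
Let $u,v$ be two solutions, and let $z=|u-v|$. Letting $\delta\to0$ in \eqref{chain}, locally in $D_R$, we get $z_t\le\Delta(az)$, where $a$ lies between two positive constants.

Extend $R$ by constants, and let $R^r$ be its mollification at the scale $r^2$. Then
\[
r^{-1}|\partial_rR^r|+|\partial_r^2R^r|+|\partial_tR^r|\le Cr^{2\alpha-2}.
\]
Near the lateral boundary, the equation $|x|=R^r(t)-r$ therefore defines a smooth function $r(t,x)$, comparable to $R(t)-|x|$, with
\[
\tfrac12\le|\nabla r|\le2,\qquad|r_t|+|\Delta r|\le Cr^{2\alpha-2}.
\]
Let $\Theta$ be smooth and positive in $\{0\le t\le T,\ |x|<R(t)\}$, and equal to $r-r^{\alpha+1/2}$ near the lateral boundary. For small $r$ we have
\[
\Theta_t+a\Delta\Theta\le Cr^{2\alpha-2}-cr^{\alpha-3/2}\le0,
\]
because $\alpha>\frac12$. Hence $\Theta_t+a\Delta\Theta\le C\Theta$ in $D_R$.

Using $\beta_\delta(\Theta)$ as a test function, we get, for every $\tau\le T$,
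\[
\int_{D_R(\tau)}z\,\beta_\delta(\Theta)\,dx\le C\int_{D_R\cap\{t<\tau\}}z\,\Theta+\frac C\delta\int_{\{\Theta\le3\delta\}}z.
\]
The set $\{\Theta\le3\delta\}$ has measure at most $C\delta$, and $z$ tends to zero uniformly at the lateral boundary. The last term thus vanishes as $\delta\to0$, and Gronwall's lemma yields $z=0$.
\end{proof}

\end{document}
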